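\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{framed}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{fact}{Fact}[section]

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\diag}{diag}
\newcommand{\real}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A subcubic cutting-plane method\\ for nonsmooth convex minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
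We present a randomized cutting-plane method that minimizes a Lipschitz convex function of $d$ variables, given by a first-order oracle, to relative accuracy $\eps$. It uses $d^{1.6}$ oracle calls and $d^{2.975}$ arithmetic operations, up to factors polylogarithmic in $d/\eps$. The fastest previous methods with a polylogarithmic dependence on $\eps$ use order $d^3$ operations. As a consequence, submodular functions can be minimized in subcubic weakly polynomial time.
\end{abstract}

\section{Introduction}

This paper is concerned with the cost of minimizing a nonsmooth convex function on $\real^d$ to high accuracy, when the function is accessible only through an oracle that returns its value and a subgradient. Lagrangian relaxation, decomposition schemes and submodular minimization all lead to problems of this kind.

The standard tools are the descendants of the cutting-plane method of Kelley~\cite{kelley} and of Cheney and Goldstein~\cite{cheney}, and the number of oracle calls they need is well understood. As long as this number does not exceed $d$, Drori and Teboulle~\cite{drori} determined the best possible accuracy exactly, and attained it with a variant of Kelley's method. For a small relative accuracy $\eps$, order $d\log(1/\eps)$ calls are necessary and sufficient~\cite{ny}.

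Much less is known about the work between the calls. The method of~\cite{drori} may choose freely between cheap subgradient steps and expensive steps that use the accumulated cuts, but its guarantee is only polynomial in $1/\eps$. The cutting-plane methods that converge linearly take an expensive step for every cut, in which they at least multiply the cut by a dense $d\times d$ matrix. Since order $d$ cuts are needed, this costs order $d^3$ operations. That bound was reached in 2015~\cite{lsw} and, to the best of our knowledge, has since been improved only by logarithmic factors.

Our main result is that the cubic cost can be avoided. We give a method whose total work, including the reading of all oracle answers, is $d^{3-1/40}$ up to polylogarithmic factors. The method queries the oracle at random points around a slowly moving average of the centers of its polytope. The randomness hides small errors in the center from the oracle, so the cuts can be collected using a rough center and then processed in batches by fast matrix multiplication.

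The result is theoretical and has three limitations. The method makes $d^{1.6}$ oracle calls rather than the optimal number, so it improves the total running time only when a call costs less than about $d^{1.4}$ operations. It relies on asymptotically fast matrix multiplication. Finally, we count operations on real numbers and do not study rounding errors.

\paragraph{Literature.}
Up to logarithmic factors, the ellipsoid method~\cite{ny} uses $d^2$ calls and $d^4$ operations. The volumetric method of Vaidya~\cite{vaidya} and the analytic center method of Atkinson and Vaidya~\cite{av} use $d$ calls and $d^{\omega+1}$ operations, where $\omega$ is an exponent for matrix multiplication. Lee, Sidford and Wong~\cite{lsw} lowered the work to $d^3$. Jiang, Lee, Song and Wong~\cite{jlsw} removed the extra logarithms and gave evidence that their cost of $d^2$ per iteration cannot be improved. Our theorem does not contradict that evidence, since we make more calls and use a function rather than a bare separation oracle. For submodular minimization on $n$ elements, \cite{lsw} gives a weakly polynomial bound of $n^2$ evaluations and $n^3$ operations, again up to logarithms. Ene and Nguyen~\cite{ene} recently obtained the same bound in strongly polynomial form.

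Several of our ingredients are borrowed. The centering procedure of \S\ref{S:centering} is a modification of the method of~\cite{av}. Querying at a running average is a standard device~\cite{lan,ns,cutkosky}. Gaussian smoothing, and the fact that samples from one Gaussian also describe its small shifts, underlie the parallel methods of~\cite{dbw,bjlls,resque}, whose complexity is polynomial in $1/\eps$. We also use lazy matrix updates~\cite{karmarkar,cls}, random subspace embeddings~\cite{sarlos}, and the testing of a hypothesis on random examples~\cite{angluin}. The new parts are the way these are combined, a dimension-free bound for the centering procedure (Proposition~\ref{P:count}), and a rule for shrinking the Gaussian that keeps it wide in almost all directions (Lemma~\ref{L:lag}).

\paragraph{Outline of the paper.}
Section~\ref{S:alg} presents the method and the main theorem, and Section~\ref{S:motivation} explains the ideas behind it. Sections~\ref{S:bundle}--\ref{S:iteration} analyze its components, and Section~\ref{S:proof} proves the theorem. Section~\ref{S:concluding} discusses extensions. Appendix~\ref{S:appendix} collects the standard facts that we use.

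\paragraph{Notation.}
We write $f^\ast$ for the minimum of $f$, $x^\ast$ for a minimizer, and $f'(x)$ for the subgradient returned by the oracle, which is a fixed measurable function of $x$. The Euclidean norm is $\|\cdot\|$, and $\|x\|_A^2=x^TAx$. We set $\ell=\log(d/\eps)$ and assume, by decreasing $\eps$ if necessary, that $\ell$ exceeds a large absolute constant. The symbol $\tO$ hides fixed powers of $\ell$. We take $\omega=2.372$. Arithmetic operations, comparisons, square roots and standard Gaussian samples have unit cost.

\section{The Algorithm and its Complexity}\label{S:alg}

Let $f:\real^d\to\real$ be convex and $L$-Lipschitz, with a minimizer within distance $R$ of a given point $x_0$. After rescaling we may take $L=R=1$ and $x_0=0$.

\subsection{A Centering Procedure}\label{S:centering}

A \emph{cut} $(a,b)$ is an inequality $\ip{a}{u}\le b$ with $a\neq0$. Put $W=\ell^2$ and $\Lambda=100W$. A \emph{bundle} is a list of constraints $s_i(u):=b_i-\ip{a_i}{u}>0$, each with a weight $w_i\in\{1,W\}$ and a mark $\kappa_i>0$. Constraints of weight $W$ are called \emph{heavy}. The barrier of the bundle and its Newton decrement are
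\[
B(u)=\tfrac12\|u\|^2-\sum_i w_i\log s_i(u),\qquad \delta_B(u)=\|\nabla B(u)\|_{\nabla^2B(u)^{-1}}.
\]
A bundle carries a \emph{center} $u$ with $\delta_B(u)\le1/20$. The empty bundle has center $0$. We denote by $|a|_\ast$ an estimate of $\|a\|_{\nabla^2B(u)^{-1}}$ that is correct within a factor of two. A cut or constraint $(a,b)$ is \emph{close} if $b-\ip{a}{u}<\Lambda|a|_\ast$. In particular, violated cuts are close.

\begin{oframed}
\noindent\textbf{Insertion of a cut $(a,b)$}
\begin{enumerate}
\item Append the heavy constraint with normal $a$ whose slack at $u$ is $\Lambda|a|_\ast$, and take this slack as its mark. Recenter.
\item While some heavy constraint with $s_i(u)\ge2\kappa_i$ is not close, lower its weight to $1$ and recenter.
\item Set $\kappa_i:=s_i(u)$ for every heavy constraint with $s_i(u)\ge2\kappa_i$.
\end{enumerate}
\end{oframed}

Appending a constraint and lowering a weight are called \emph{updates}. There are at most twice as many updates as insertions. An update changes $\nabla B(u)$ by at most $2W/\Lambda=1/50$ in the local dual norm, and the new Hessian is at least $1-4W/\Lambda^2$ times the old one. Hence $\delta_B(u)\le1/10$ after the update, and recentering takes a single, possibly inexact, Newton step (Fact~\ref{F:newton}).

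Note that constraints are never removed, and that an insertion does not use the value of $b$. If the cut is close, the appended constraint is a relaxation of it.

\subsection{The Algorithm: a Delayed Cutting-Plane Method (DCM)}

The method receives a target value $v$. A query at $x$ yields the cut
\begin{equation}\label{E:cut}
g=f'(x),\qquad b=\ip{g}{x}+v-f(x),
\end{equation}
which is valid on $\{f\le v\}$. If $g=0$, we stop and return $x$.

Fix $0<\gamma\le1/40$ and let $p=\lceil d^\gamma\rceil$, $\lambda=p^2$ and $\theta=10^{-4}$. The integers $P=\tO(p^2)$ and $k=\tO(p^4)$ are chosen in Lemmas~\ref{L:null} and~\ref{L:sketch}. We set
\begin{equation}\label{E:param}
\tau=\frac{1}{\ell^2\lambda\sqrt{dP}},\qquad T=\lceil2\ell/\tau\rceil,\qquad N=\lceil20T\ell^2\rceil .
\end{equation}

The method maintains a Gaussian $\cN(m,Q^{-1}/d)$ and a \emph{main bundle} in $\real^d$, with barrier $B$ and center $c$. It also maintains, in implicit form, two matrices $H$ and $M$ with
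\begin{equation}\label{E:HM}
\tfrac12\nabla^2B(c)\preceq H\preceq2\nabla^2B(c),\qquad H\preceq M,\qquad Q\preceq2\lambda^2M .
\end{equation}
They are constructed in Section~\ref{S:linalg} so that $H^{-1}-M^{-1}$ has low rank.

\begin{oframed}
\noindent\textbf{Algorithm DCM}

\medskip\noindent\textbf{Initialization:} Set $m:=0$ and $Q:=I$, and let the main bundle be empty.

\medskip\noindent\textbf{Iteration:} Draw $d\times k$ matrices $V$ and $U$ with independent columns distributed as $\cN(0,M^{-1}/k)$ and $\cN(0,H^{-1}/k)$, respectively. Let
\[
K=\theta\,(H^{-1}-M^{-1}+VV^T).
\]
Start an empty \emph{auxiliary bundle} in the variable $u$, where $x=c+K^{1/2}u$. It uses exact norms and exact Newton steps, and a cut $(g,b)$ enters it as $(K^{1/2}g,\,b-\ip{g}{c})$.

Let $G=(g_1,\dots,g_j)$ list the cuts inserted so far in this iteration, and let $w_i$ and $s_i$ be the current weights and slacks of their constraints. The auxiliary center has the form $u=K^{1/2}h$ with $h\in\range G$. Define
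\begin{gather*}
\tilde x=c+Kh,\qquad \hat x=c+\theta(H^{-1}-M^{-1})h,\\
e(g)^2=\min_{\beta\in\real^j}\Big\{\theta\|U^T(g-G\beta)\|^2+\sum_i\beta_i^2s_i^2/w_i\Big\}.
\end{gather*}

\noindent\emph{Test.} Query the oracle at $N$ independent samples of $\cN((1-\tau)m+\tau\hat x,\,Q^{-1}/d)$. A cut \emph{passes} if $b-\ip{g}{\tilde x}\ge3e(g)$. If all $N$ cuts pass, take a serious step. Otherwise insert the first failing cut into the auxiliary bundle. If now $j=P$ or $\|u\|^2>P$, take a null step, and if not, repeat the test.

\medskip\noindent\emph{Null step.} While one of the cuts $(g_i,b_i)$, as returned by~\eqref{E:cut}, is close for the main bundle, insert it there. This ends the iteration.

\medskip\noindent\emph{Serious step.} Let $y$ minimize $\|y-\hat x\|_M$ subject to $G^Ty=G^T\tilde x$, and let
\[
E=H/\theta+\sum_i w_ig_ig_i^T/s_i^2,\qquad A=I-\tau(Q+E)^{-1}E .
\]
Set $m:=(1-\tau)m+\tau y$ and $Q:=A^{-T}QA^{-1}$. This ends the iteration.

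\medskip\noindent\textbf{Output:} The point $m$, after $T$ serious steps.
\end{oframed}

The matrix $K^{1/2}$ is never formed. All computations in the auxiliary bundle take place in the span of its normals and need only the numbers $g_i^TKg_{i'}$.

\subsection{A Subcubic Bound for DCM}

\begin{theorem}\label{T:main}
Let $0<\gamma\le1/40$ and $0<\eps<1/2$. Algorithm DCM, combined with bisection on $v$, finds a point $\bar x$ that satisfies
\[
f(\bar x)-f^\ast\le\eps LR
\]
with probability at least $1-\eps$. It uses $\tO(d^{3/2+4\gamma})$ oracle calls and $\tO(d^{3-\gamma})$ arithmetic operations. For $\gamma=1/40$ these bounds are $\tO(d^{1.6})$ and $\tO(d^{2.975})$.
\end{theorem}

\begin{corollary}\label{C:sfm}
An integer-valued submodular function on $n$ elements, bounded by $F_{\max}$ in absolute value, can be minimized with probability at least $1-1/n$ using $n^{2.6}$ evaluations and $n^{2.975}$ arithmetic operations, up to factors polylogarithmic in $nF_{\max}$.
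\end{corollary}

\section{Motivation}\label{S:motivation}

\subsection{The Cost of a Cut}

An analytic center method queries the oracle at $c$, receives a normal $g$, and moves along $H^{-1}g$. Most of the work can be amortized by lazy updates, but not the product $H^{-1}g$. Fast matrix multiplication computes $d^{0.1}$ such products for essentially the price of one, provided that they are requested together. The difficulty is that each query depends on the previous product.

\subsection{The Proposed Approach}

If a point $y$ satisfies the cut~\eqref{E:cut} generated at $x^+=(1-\tau)x+\tau y$, then
\[
f(x^+)+\ip{g}{y-x^+}\le v\qquad\text{and}\qquad f(x^+)+\ip{g}{x-x^+}\le f(x).
\]
Averaging with weights $\tau$ and $1-\tau$ gives
\begin{equation}\label{E:descent}
f(x^+)-v\le(1-\tau)(f(x)-v).
\end{equation}
So it suffices to find such a point $y$ about $\ell/\tau$ times. We let $x$ be Gaussian and ask only that~\eqref{E:descent} hold with probability close to one. The distribution of $x^+$ is then insensitive to moderate changes of $y$, so we can sample the relevant cuts before we know $y$ precisely.

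The auxiliary bundle searches for $y$ using a small random sketch in place of $H^{-1}$. If it succeeds, we take a serious step. If it fails, the cuts that it has collected force many insertions into the main bundle, and these share one matrix product.

There is one obstacle. In some directions the Gaussian can be far narrower than the ellipsoid defined by $H$, and there the oracle does notice small changes of $y$. We show that such directions are few. The low-rank matrix $H^{-1}-M^{-1}$ treats them exactly, and only $M^{-1}$ is sketched.

\medskip
In Sections~\ref{S:bundle}--\ref{S:iteration} we assume that $v\ge f^\ast+\eps$. Each probabilistic statement is conditional on the past, and on no earlier statement having failed.

\section{Analysis of the Centering Procedure}\label{S:bundle}

The procedure does not depend on the scaling of the cuts, so in this section all normals are unit vectors. We write $\nu=\sum_iw_i$.

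\begin{lemma}\label{L:cert}
If $\delta_B(u)\le1/10$ and $s_i(z)\ge0$ for all $i$, then
\[
\|u\|^2+\sum_iw_i\frac{s_i(z)}{s_i(u)}\le\|z\|^2+3\nu+1 .
\]
\end{lemma}
\begin{proof}
Let $r_i=s_i(z)/s_i(u)$. Then
\[
\ip{\nabla B(u)}{z-u}=\tfrac12\big(\|z\|^2-\|u\|^2-\|z-u\|^2\big)+\sum_iw_i(1-r_i).
\]
The left side is at least $-\frac1{10}\|z-u\|_{\nabla^2B(u)}\ge-\frac1{10}\big(\|z-u\|+\sum_iw_i(r_i+1)\big)$. Rearranging gives the claim.
\end{proof}

The next bound will be applied to both bundles. It does not involve the ambient dimension.

\begin{proposition}\label{P:count}
Suppose that every inserted cut $(a,b)$ was close when it was inserted. Suppose also that there are a point $z$ and a subspace $\cL$, with $\|z\|^2+\dim\cL\le e^{O(\ell)}$, such that all these cuts satisfy
\begin{equation}\label{E:margin}
b-\ip{a}{z}\ge\max\big\{e^{-O(\ell)}\|a\|,\ 8\Lambda\dist(a,\cL)\big\}.
\end{equation}
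Then the number of insertions and $\|u\|^2$ are both $\tO(1+\|z\|^2+\dim\cL)$.
\end{proposition}
\begin{proof}
We may assume that the number $n$ of insertions is $e^{O(\ell)}$, since otherwise an initial segment would contradict the bound. The constraints are relaxations of the cuts, so $s_i(z)$ is at least the right side of~\eqref{E:margin}.

Whenever a mark is set, it equals a slack at a point of decrement at most $1/10$, and it is at most $\Lambda|a_i|_\ast$. By Lemma~\ref{L:cert} and $\nabla^2B\succeq I$,
\[
e^{-O(\ell)}\le\kappa_i\le2\Lambda .
\]
Divide the final constraints into three groups: $n_0$ of weight one, $n_1$ heavy ones with $\dist(a_i,\cL)\le\kappa_i/(4\Lambda)$, and $n_2$ other heavy ones.

\emph{Step I: bounding $n_1$.} Order the second group by the time at which each mark was last set, breaking ties arbitrarily. Let $q_i=a_i/\kappa_i$ and $C_i=I+\sum_{i'<i}q_{i'}q_{i'}^T$. When $\kappa_i$ was last set, every heavy constraint had a slack less than twice its mark, and the earlier members of the group already had their final marks. So the Hessian at that time dominated $C_i$, and $\kappa_i\le\Lambda|a_i|_\ast$ gives $q_i^TC_i^{-1}q_i\ge1/(4\Lambda^2)$. Therefore
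\[
\log\det\Big(I+\sum_iq_iq_i^T\Big)\ge\frac{n_1}{8\Lambda^2}.
\]
The determinant is at most the product of those of the diagonal blocks on $\cL$ and $\cL^\perp$. Hence the left side is at most $O(\ell)\dim\cL+n_1/(16\Lambda^2)$, and $n_1=\tO(\dim\cL)$.

\emph{Step II: a potential.} Let $\Phi$ be the minimum of $B+\sum_iw_i\log\kappa_i$, which is initially $0$. By Fact~\ref{F:newton}, the value of this function at the current point is within $1$ of $\Phi$, both before and after an update. Appending a constraint does not change that value, so it lowers $\Phi$ by at most $1$. Lowering a weight raises $\Phi$ by at least $(W-1)\log2-1\ge W/2$. Raising a mark also raises $\Phi$. Thus $\Phi\ge Wn_0/2-n$.

For an upper bound, evaluate at $z$. Every constraint has $\log(\kappa_i/s_i(z))\le O(\ell)$, and those of the third group have $s_i(z)\ge2\kappa_i$. We obtain
\[
\tfrac12Wn_0-(n_0+n_1+n_2)\le\tfrac12\|z\|^2+O(\ell)\,n_0+O(\ell W)\,n_1-Wn_2\log2 .
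\]
Since $W=\ell^2$, it follows that $n_0+n_2=\tO(\|z\|^2+n_1)$. The bound on $\|u\|^2$ follows from Lemma~\ref{L:cert}.
\end{proof}

Every cut~\eqref{E:cut} has $b-\ip{g}{x^\ast}\ge v-f^\ast\ge\eps\|g\|$. We can therefore apply the last two results to the main bundle, with $z=x^\ast$ and $\cL=\real^d$. It receives $\tO(d)$ insertions in total, and at every point $x$ with $\delta_B(x)\le1/10$,
\begin{equation}\label{E:mainbounds}
\nu=\tO(d),\qquad\|x\|^2=\tO(d),\qquad|\log s_i(x)|=O(\ell).
\end{equation}
The upper bound on $s_i(x)$ holds because this slack was at most $2\Lambda$ at an earlier center.

We also need to know that a few updates can change only a few slacks. Let $\varphi(r)=r-1-\log r$.

\begin{lemma}\label{L:window}
Let $B'$ be the main barrier at most $n\ge1$ updates after $B$. Suppose $\delta_B(x)\le1/10$ and $\delta_{B'}(x')\le1/10$, and put $r_i=s_i(x')/s_i(x)$. Then, with the constraints and weights of $B$,
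\[
\sum_iw_i\varphi(r_i)=\tO(n)\qquad\text{and}\qquad\|x'-x\|_{\nabla^2B(x)}=\tO(n).
\]
\end{lemma}
\begin{proof}
By~\eqref{E:mainbounds} and Fact~\ref{F:newton}, each update changes the minimum of the barrier by $\tO(1)$, and $|B(x')-B'(x')|=\tO(n)$. Hence $B(x')-B(x)\le\tO(n)$. Let
\[
D=B(x')-B(x)-\ip{\nabla B(x)}{x'-x}=\tfrac12\|x'-x\|^2+\sum_iw_i\varphi(r_i).
\]
The elementary inequality $(r-1)^2\le4\varphi(r)+8\varphi(r)^2$ gives $\|x'-x\|_{\nabla^2B(x)}\le3D+1$. So $D\le\tO(n)+(3D+1)/10$, and both claims follow.
\end{proof}

\section{Maintaining the Main Bundle}\label{S:linalg}

\subsection{The Gaussian is Narrow in Few Directions}

\begin{lemma}\label{L:lag}
At any time, the matrix $H_0=\nabla^2B(c)$ satisfies
\[
\tr\big[Q(Q+\lambda^2H_0)^{-1}\big]=\tO(d/\lambda).
\]
\end{lemma}
\begin{proof}
Consider an earlier serious step $t$, with main center $c_t$, main weights $w_i$, and matrices $E_t$ and $Q_t$. The main constraints of that time are still present. Put $r_i=s_i(c)/s_i(c_t)$. Lemma~\ref{L:cert} and~\eqref{E:mainbounds} give $\sum_iw_ir_i=\tO(d)$. Moreover, $H_0\succeq I$ and $\|a_i\|_{H_0^{-1}}\le s_i(c)$.

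By~\eqref{E:HM} we can write $E_t\preceq Y+Z$. Here $Z$ collects the terms of the auxiliary cuts and of the main constraints with $r_i>\lambda$, and $Y$ collects the remaining terms. Then
\[
\rank Z\le P+\tO(d/\lambda)=\tO(d/\lambda),\qquad
\tr(H_0^{-1}Y)\le\frac2\theta\Big(d+\sum_{r_i\le\lambda}w_ir_i^2\Big)=\tO(d\lambda).
\]

Choose a basis in which $Q_t=I$ and $E_t=\diag(\sigma_i)$. In this basis $Q_{t+1}$ is diagonal with entries $(1-\tau\sigma_i/(1+\sigma_i))^{-2}$. So $F=(Q_{t+1}-Q_t)/(3\tau)$ satisfies $0\preceq F\preceq Q_t$ and $F\preceq E_t$.

Let $C_t=Q_t+\lambda^2H_0$. Compute the trace of $C_t^{-1/2}FC_t^{-1/2}\preceq I$ separately on the range of $C_t^{-1/2}Z$ and on its orthogonal complement. This yields
\[
\tr(C_t^{-1}F)\le\rank Z+\tr(C_t^{-1}Y)=\tO(d/\lambda).
\]
By concavity, $\log\det C_{t+1}-\log\det C_t\le\tau\,\tO(d/\lambda)$. There are at most $T=\tO(1/\tau)$ serious steps, and initially $Q=I\preceq H_0$. Hence
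\[
\log\det(I+\lambda^{-2}H_0^{-1}Q)=\tO(d/\lambda).
\]
The claim follows from $t/(1+t)\le\log(1+t)$.
\end{proof}

\subsection{The Cost of an Update}

We divide the run into \emph{epochs}. A new epoch begins after every serious step, and whenever $J=\lceil d^{2/5}\rceil$ updates of the main bundle have been made in the current one.

\begin{proposition}\label{P:linalg}
The main bundle, and matrices $H$ and $M$ satisfying~\eqref{E:HM}, can be maintained with failure probability at most $e^{-\ell^2}$ per epoch, update and iteration, at the following costs:
\begin{enumerate}
\item[(i)] $\tO(d^\omega)$ per epoch;
\item[(ii)] $\tO(d^{1.9})$ per update;
\item[(iii)] $\tO(d^2)$ per iteration, which includes drawing $V$ and $U$;
\item[(iv)] $\tO(d^2/\lambda)$ per product of $H^{-1}-M^{-1}$ with a vector.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The start of an epoch.} Let $B^0$, $c^0$ and $s_i^0$ be the barrier, center and slacks at that time, and let $H_0=\nabla^2B^0(c^0)$. Let $\hat Q$ be the empirical second moment of $\tO(d/\lambda)$ samples of $\cN(0,Q)$. Apply Fact~\ref{F:cov} after multiplying the samples by $(Q+\lambda^2H_0)^{-1/2}$. By Lemma~\ref{L:lag}, with the required probability $Q\preceq\hat Q+\frac12(Q+\lambda^2H_0)$. So
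\[
M_0:=H_0+\hat Q\qquad\text{satisfies}\qquad Q\preceq2\lambda^2M_0 .
\]
We compute $H_0^{-1}$, $M_0^{-1}$, and a factorization of their difference, which has rank $\tO(d/\lambda)$.

We also keep a \emph{table} of $\tO(d)$ vectors. It contains the normals of the main bundle, the vector $\nabla B^0(c^0)$, the cuts of the current null step, and some random vectors described below. For all $a,a'$ in the table we store $H_0^{-1}a$, $M_0^{-1}a$, and their inner products with $a'$. All of this costs $\tO(d^\omega)$. Extending the table by $\tO(P)$ vectors at the start of a null step costs $\tO(d^2)$, by Fact~\ref{F:mm}. Cuts that were not inserted are discarded when that step ends.

\emph{The matrices $H$ and $M$.} Let $c$ be the current point, so that $\delta_B(c)\le1/10$, and write $s_i=s_i(c)=(1+\rho_i)s_i^0$ for the constraints of $B^0$. Lemma~\ref{L:window} bounds the weighted sum of the $\varphi(1+\rho_i)$ by a number $\bar D=\tO(J)$, which we take to be at least $1$. Put $\zeta=1/(\ell\sqrt{\bar D})$.

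Let $S$ consist of the constraints appended or reweighted during the epoch and of those with $|\rho_i|>\zeta$. Then
\[
|S|=\tO(J^2)=\tO(d^{0.8}),\qquad\sum_{i\notin S}w_i\rho_i^2\le3\bar D .
\]
Let $B_S$ be obtained from $B$ by replacing each term with $i\notin S$ by its second-order Taylor polynomial at $c^0$. We define
\[
H=\nabla^2B_S(c)=I+\sum_{i\notin S}\frac{w_ia_ia_i^T}{(s_i^0)^2}+\sum_{i\in S}\frac{w_ia_ia_i^T}{s_i^2},
\qquad M=M_0+\sum_{i\in S}\frac{w_ia_ia_i^T}{s_i^2}.
\]
Then $H$ is within a factor $1\pm3\zeta$ of $\nabla^2B(c)$, and~\eqref{E:HM} holds.

Both $H-H_0$ and $M-M_0$ are combinations of the matrices $a_ia_i^T$ with $i\in S$. Using the table, the Woodbury identity gives $H^{-1}-H_0^{-1}$ and $M^{-1}-M_0^{-1}$ in factored form in $\tO(|S|^\omega+d|S|)=\tO(d^{1.9})$ operations. Thus $H^{-1}-M^{-1}$ is a sum of three factored matrices of rank $\tO(d/\lambda)$, which proves (iv). We also obtain:
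\begin{quote}
$(\ast)$ If $q$ is a combination of $O(|S|+1)$ table vectors, then $H^{-1}q$ and its inner products with all table vectors cost $\tO(d^{1.8})$ operations.
\end{quote}

\emph{Recentering.} We use the step $c^+=c-H^{-1}\nabla B_S(c)$. We have
\[
\nabla B(c)-\nabla B_S(c)=\sum_{i\notin S}w_i\rho_i^2\,a_i/s_i,
\]
and the local dual norm of this vector is at most $(\sum_{i\notin S}w_i\rho_i^4)^{1/2}\le\sqrt3/\ell$. So $c^+$ differs from the exact Newton iterate by $O(1/\ell)$ in the local norm, and Fact~\ref{F:newton} gives $\delta_B(c^+)\le1/20$.

The vector $\nabla B_S(c)$ equals $\nabla B^0(c^0)+H_0(c-c^0)$ plus a combination of the $a_i$ with $i\in S$. Therefore
\[
c^+=c^0-H^{-1}\Big(\nabla B^0(c^0)+\sum_{i\in S}t_ia_i\Big),
\]
where the $t_i$ are explicit in terms of the weights and slacks. By $(\ast)$, the point $c^+$ and all its slacks cost $\tO(d^{1.8})$.

\emph{The estimates $|a|_\ast$.} Write $H=I+\sum_iD_ia_ia_i^T$ with $D_i\ge0$. If $z\sim\cN(0,I)$ and $z_i\sim\cN(0,1)$ are independent, then
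\begin{equation}\label{E:sample}
H^{-1}\Big(z+\sum_i\sqrt{D_i}\,z_ia_i\Big)\sim\cN(0,H^{-1}).
\end{equation}
By Fact~\ref{F:cov}, inner products with $O(\ell^2)$ fresh samples give valid estimates $|a|_\ast$ for all constraints and cuts at once.

For each of the $\tO(J)$ samples needed after the updates of an epoch, we put in the table, at the start of the epoch, the parenthesis of~\eqref{E:sample} formed with the coefficients of $H_0$. When the sample is needed, only the terms with $i\in S$ have to be corrected, so $(\ast)$ applies. Each prepared vector is used once and has no earlier influence on the run. The samples needed at the start of a null step enter the table together with its cuts. This completes the proof of (i) and (ii).

Finally, $U$ is drawn by~\eqref{E:sample}, and $V$ by the analogous formula for $M$. Since $k=\tO(d^{0.1})$, Fact~\ref{F:mm} gives (iii).
\end{proof}

\section{Analysis of an Iteration}\label{S:iteration}

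\subsection{Accuracy of the Sketches}

The cuts depend on the sketches, so the usual embedding bound needs an additional argument. Let $\eta=1/(10\sqrt P)$.

\begin{lemma}\label{L:sketch}
For a suitable $k=\tO(P^2)$, the following holds in an iteration with probability at least $1-e^{-\ell^2}$. For every test, every cut $g$ sampled in it, and every $z\in\range(G,g)$,
\begin{equation}\label{E:embed}
\big|\|V^Tz\|^2-\|z\|_{M^{-1}}^2\big|\le\eta\|z\|_{M^{-1}}^2,\qquad
\big|\|U^Tz\|^2-\|z\|_{H^{-1}}^2\big|\le\eta\|z\|_{H^{-1}}^2 .
\end{equation}
\end{lemma}
\begin{proof}
Condition on the past, and on the standard Gaussian vectors from which the queries of this iteration are formed. Fix indices $i_1,\dots,i_n\in\{1,\dots,N\}$ with $n\le P$. Consider the modified run that inserts cut number $i_j$ of test $j$, whatever the outcome of the test. We stop this run if it meets a zero normal. It produces vectors $g_1,\dots,g_n$ that do not depend on $U$. Moreover, $g_{j+1}$ depends on $V$ only through $V^Tg_1,\dots,V^Tg_j$, since these determine $h$ and hence $\hat x$.

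Let $z_1,z_2,\dots$ be obtained from $g_1,g_2,\dots$ by the Gram--Schmidt process in the inner product of $M^{-1}$. By rotation invariance, $V^Tz_j$ has law $\cN(0,I/k)$ given $V^Tz_1,\dots,V^Tz_{j-1}$. These vectors are therefore independent. By Fact~\ref{F:cov}, if $k\ge C(P+t)/\eta^2$, the first inequality of~\eqref{E:embed} holds on the span of $g_1,\dots,g_n$ except with probability $e^{-t}$. The same is true of the second.

Every subspace in the statement arises from one of at most $(N+1)^P$ index sequences. Since $\log N=O(\ell)$, we conclude by a union bound with $t=\tO(P)$.
\end{proof}

In the rest of this section we assume~\eqref{E:embed}. Since $M^{-1}\preceq H^{-1}$, it implies that on the same subspaces
\begin{equation}\label{E:K}
0.9\,\theta\|z\|_{H^{-1}}^2\le\|z\|_K^2\le1.1\,\theta\|z\|_{H^{-1}}^2 .
\end{equation}
For the analysis we define $y$ and $E$ at every test, by the formulas of the serious step.

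\begin{lemma}\label{L:test}
In every test:
\begin{enumerate}
\item[(a)] $\|y-\hat x\|_Q\le\lambda\sqrt P$;
\item[(b)] a cut that fails is close for the auxiliary bundle;
\item[(c)] a cut that passes satisfies
\begin{equation}\label{E:good}
\ip{g}{y}+\|g\|_{E^{-1}}\le b .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
During a test $\|h\|_K^2=\|u\|^2\le P$, so~\eqref{E:K} gives $\sqrt\theta\,\|h\|_{M^{-1}}\le1.1\sqrt P$. We have $\tilde x-\hat x=\theta VV^Th$, and $y-\hat x=M^{-1}z$ for some $z\in\range G$. Since $G^Ty=G^T\tilde x$,
\[
\|z\|_{M^{-1}}^2=\theta z^TVV^Th\le1.1\,\theta\|z\|_{M^{-1}}\|h\|_{M^{-1}} .
\]
Thus $\|y-\hat x\|_M\le1.21\sqrt{\theta P}$, and (a) follows from~\eqref{E:HM}.

Next, we have the identity
\begin{equation}\label{E:dual}
\|g\|_{E^{-1}}^2=\min_\beta\Big\{\theta\|g-G\beta\|_{H^{-1}}^2+\sum_i\beta_i^2s_i^2/w_i\Big\}.
\end{equation}
The same formula with $K$ in place of $\theta H^{-1}$ gives $|K^{1/2}g|_\ast^2$ for the auxiliary bundle. By~\eqref{E:embed} and~\eqref{E:K}, both $e(g)$ and $|K^{1/2}g|_\ast$ are within a factor $1.1$ of $\|g\|_{E^{-1}}$. The slack of the cut at the auxiliary center is $b-\ip{g}{\tilde x}$, so (b) follows.

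A cut that passes has $b-\ip{g}{\tilde x}\ge2\|g\|_{E^{-1}}$. Let $g^\perp$ be the component of $g$ that is orthogonal to $\range G$ in the inner product of $M^{-1}$. By~\eqref{E:dual}, $\sqrt\theta\,\|g^\perp\|_{M^{-1}}\le\|g\|_{E^{-1}}$. As $g^\perp$ is orthogonal to both $z$ and $h$, \eqref{E:embed} yields
\[
|\ip{g}{\tilde x-y}|=\theta\,|h^TVV^Tg^\perp|\le\eta\theta\|h\|_{M^{-1}}\|g^\perp\|_{M^{-1}}\le\|g\|_{E^{-1}},
\]
which proves (c).
\end{proof}

\subsection{Null Steps}

\begin{lemma}\label{L:null}
For a sufficiently large $P=\tO(p^2)$, every null step makes at least $p$ insertions into the main bundle.
\end{lemma}
\begin{proof}
Suppose that a null step makes fewer insertions, and ends with barrier $B'$ and center $c'$. We use $c'$ to apply Proposition~\ref{P:count} to the auxiliary bundle.

By Lemma~\ref{L:window}, $\|c'-c\|_H=\tO(p)$, and only $\tO(p)$ slacks have dropped below half of their value. Hence
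\[
\nabla^2B'(c')\preceq8H+Z\qquad\text{for some }Z\succeq0\text{ of rank }\tO(p).
\]
Let $\cL_0$ be the projection of $\range Z$ onto $\range G$ in the inner product of $H^{-1}$. When the step ends, none of the cuts $(g_i,b_i)$ is close. Therefore
\begin{equation}\label{E:comparator}
b_i-\ip{g_i}{c'}\ge\frac\Lambda2\|g_i\|_{\nabla^2B'(c')^{-1}}
\ge\frac\Lambda6\min_{q\in\range Z}\|g_i-q\|_{H^{-1}}
\ge\frac\Lambda6\min_{q\in\cL_0}\|g_i-q\|_{H^{-1}} .
\end{equation}

By~\eqref{E:K}, the functional $g\mapsto\ip{g}{c'-c}$ on $\range G$ can be written as $g\mapsto\ip{K^{1/2}g}{z}$ with $\|z\|=\tO(p)$. The left side of~\eqref{E:comparator} is then the slack of the $i$th auxiliary cut at $z$. By~\eqref{E:K} and $\sqrt\theta=1/100$, it is at least $8\Lambda\dist(K^{1/2}g_i,\cL)$, where $\cL=K^{1/2}\cL_0$. By the first inequality of~\eqref{E:comparator} and by~\eqref{E:mainbounds}, it is also at least $e^{-O(\ell)}\|g_i\|\ge e^{-O(\ell)}\|K^{1/2}g_i\|$.

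In view of Lemma~\ref{L:test}(b), Proposition~\ref{P:count} applies. It bounds both $j$ and $\|u\|^2$ by a quantity $\tO(p^2)$ that does not depend on $P$. If $P$ exceeds this quantity, the null step could not have been triggered.
\end{proof}

\subsection{Serious Steps}

Call a serious step \emph{sound} if the cut at a random point of the distribution of its last test violates~\eqref{E:good} with probability at most $1/(20T)$. The pair $(y,E)$ is determined before the samples of a test are drawn. If its violation probability exceeds $1/(20T)$, then all $N$ cuts satisfy~\eqref{E:good} with probability at most $e^{-\ell^2}$. By Lemma~\ref{L:test}(c), outside these events every serious step is sound.

\begin{lemma}\label{L:serious}
If all $T$ serious steps are sound, the output satisfies $f(m)\le v+\eps$.
\end{lemma}
\begin{proof}
Fix the run, and let $m_t,Q_t,y_t,E_t,A_t$ be the data of serious step $t=0,\dots,T-1$. For the analysis only, draw $\xi_0\sim\cN(0,I/d)$ and set
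\[
\psi_t=y_t+(Q_t+E_t)^{-1}Q_t(\xi_t-m_t),\qquad \xi_{t+1}=(1-\tau)\xi_t+\tau\psi_t .
\]
Then $\xi_{t+1}-m_{t+1}=A_t(\xi_t-m_t)$. It follows that $\xi_t\sim\cN(m_t,Q_t^{-1}/d)$ and $\|\xi_t-m_t\|_{Q_t}=\|\xi_0\|$ for all $t$.

Take a basis in which $Q_t=I$ and $E_t=\diag(\sigma_i)$. Since $\sigma/(1+\sigma)^2\le1/4$, we get
\begin{equation}\label{E:psi}
\|\psi_t-y_t\|_{E_t}\le\|\xi_0\|/2 .
\end{equation}
In the same basis, $A_t$ is diagonal with entries in $[1-\tau,1]$. After a translation and a scaling by $\sqrt d$, the distribution of the last test becomes $\cN(0,I)$ and that of $\xi_{t+1}$ becomes $\cN(\mu,A_t^2)$. Lemma~\ref{L:test}(a) and~\eqref{E:param} give $\|\mu\|\le\tau\lambda\sqrt{dP}=\ell^{-2}$. By Lemma~\ref{L:overlap}, the cut at $\xi_{t+1}$ violates~\eqref{E:good} with probability at most $e/(20T)+e^{3-\ell^2/2}\le1/(5T)$.

By Markov's inequality, $\|\xi_0\|\le2$ with probability at least $3/4$. So, with probability greater than $1/2$, we have $\|\xi_0\|\le2$ and no violation occurs. On this event, \eqref{E:good} and~\eqref{E:psi} show that each $\psi_t$ satisfies the cut generated at $\xi_{t+1}$. Applying~\eqref{E:descent} $T$ times gives
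\[
f(\xi_T)-v\le(1-\tau)^T(f(\xi_0)-v)\le3e^{-2\ell}\le\eps .
\]
Thus the convex set $\{f\le v+\eps\}$ has probability greater than $1/2$ under a distribution that is symmetric about $m_T$. It contains a pair of opposite points, and hence it contains $m_T$.
\end{proof}

\section{The Complexity: Proof of Theorem~\ref{T:main}}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose first that $v\ge f^\ast+\eps$, and that none of the exceptional events above occurs. The main bundle receives $\tO(d)$ insertions, so by Lemma~\ref{L:null} there are $\tO(d/p)$ null steps. There are $T=\tO(p^3\sqrt d)=\tO(d^{0.575})$ serious steps. Altogether there are $\tO(d/p)$ iterations, $\tO(dp)$ tests and $\tO(d^{0.6})$ epochs. The number of oracle calls is
\[
\tO(dp)\cdot N=\tO(d^{3/2}p^4)=\tO(d^{3/2+4\gamma}).
\]
The arithmetic is accounted for as follows.
\begin{center}
\renewcommand{\arraystretch}{1.25}
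\begin{tabular}{llll}
Task & Number & Cost of each & Total\\ \hline
Epochs and serious steps & $\tO(d^{0.6})$ & $\tO(d^\omega)$ & $\tO(d^{2.972})$\\
Updates of the main bundle & $\tO(d)$ & $\tO(d^{1.9})$ & $\tO(d^{2.9})$\\
Sketches and table extensions & $\tO(d/p)$ & $\tO(d^2)$ & $\tO(d^3/p)$\\
Auxiliary insertions & $\tO(dp)$ & $\tO(d^2/p^2)$ & $\tO(d^3/p)$\\
Batches of $d$ Gaussian samples & $\tO(d^{0.6})$ & $\tO(d^\omega)$ & $\tO(d^{2.972})$\\
Checking whether a cut passes & $\tO(d^{1.6})$ & $\tO(d^{1.1})$ & $\tO(d^{2.7})$
\end{tabular}
\end{center}

The first three rows follow from Proposition~\ref{P:linalg} and Fact~\ref{F:mm}. An auxiliary insertion needs one product with $H^{-1}-M^{-1}$, which is stored. Its remaining work consists of $O(d(k+P))$ operations to form the inner products and the points $\hat x$ and $\tilde x$, and of Newton steps and factorizations in dimension $\tO(d^{0.1})$. For the fifth row, $Q$ changes only at serious steps, so the samples of $\cN(0,Q^{-1}/d)$ can be produced $d$ at a time by one matrix product. For the last row, evaluating $e(g)$ takes $O(dk+k^2)$ operations. The total is $\tO(d^{3-\gamma})$, and by Lemma~\ref{L:serious} the output has value at most $v+\eps$.

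Until the first exceptional event these bounds are in force, so there are only $e^{O(\ell)}$ opportunities for one to occur. The probability that any occurs is therefore at most $e^{O(\ell)-\ell^2}\le e^{-2\ell}$.

For an arbitrary $v$, we stop the run if it exceeds the above budgets or meets an undefined operation. We call the run \emph{successful} if it returns a point of value at most $v+\eps$. Starting from the interval $[f(0)-1,f(0)]$, we run the method with the midpoint as $v$. We keep the lower half after a success and the upper half otherwise.

With probability at least $1-\eps$, throughout $O(\ell)$ such rounds the lower endpoint is at most $f^\ast+\eps$. We also always hold a point whose value exceeds the upper endpoint by at most $\eps$. Once the interval is shorter than $\eps$, this point has value at most $f^\ast+3\eps$. Replacing $\eps$ by $\eps/3$ completes the proof.
\end{proof}

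\begin{proof}[Proof of Corollary~\ref{C:sfm}]
Let $\hat f$ be the Lov\'asz extension~\cite{lovasz} of the submodular function, defined on all of $\real^n$. It is convex, its subgradients have entries of absolute value at most $2F_{\max}$, and a first-order query costs $n+1$ evaluations and one sort. Apply Theorem~\ref{T:main} to
\[
f(x)=\hat f(x)+2F_{\max}\sum_i\dist(x_i,[0,1]),
\]
with $L=4F_{\max}\sqrt n$, $R=\sqrt n$ and $\eps=1/(8nF_{\max})$. Projection onto $[0,1]^n$ does not increase $f$, and on this cube $\hat f(x)$ is an average of the values of the level sets of $x$. So the best level set of the projected output is within $1/2$ of the minimum, and by integrality it is optimal.
\end{proof}

\section{Concluding Remarks}\label{S:concluding}

We have shown that a convex function given by a first-order oracle can be minimized to high accuracy in subcubic time. We end with two extensions and the questions that remain.

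\paragraph{Inexact Subgradients.}
Suppose that the oracle returns only an affine minorant of $f$ whose value at the query point is within $\tau\eps$ of $f$. The corresponding cut is still valid, and~\eqref{E:descent} acquires an additive term $\tau\eps$. The bound of Lemma~\ref{L:serious} grows by $\eps$, and the rest of its analysis is unchanged.

\paragraph{Constraints.}
Let $X$ be a closed convex set that lies between the balls of radii $r$ and $1$ about the origin and is given by a deterministic separation oracle. Let $\pi$ be its gauge. Minimizing $\ip{a}{x}$ over $X$, for a unit vector $a$, is equivalent to minimizing $\ip{a}{x}+\max\{\pi(x)-1,0\}$ over $\real^d$. Bisection along the ray through $x$ provides an inexact oracle of the above kind. So the bounds of Theorem~\ref{T:main} also hold for this problem, with $\ell=\log(d/(r\eps))$. Our argument does not apply when no interior point is known.

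\paragraph{Open Questions.}
We have not optimized the exponents. The main question left open is whether subcubic time can be combined with $\tO(d)$ oracle calls. We also do not know whether randomization or fast matrix multiplication can be avoided.

\appendix
\section{Appendix: Standard Facts}\label{S:appendix}

The barrier of a bundle is self-concordant, since its weights are at least one. The first fact follows from the standard estimates in~\cite[Section~4.1]{nesterov}.

\begin{fact}\label{F:newton}
If $\delta_B(u)\le1/10$, then $B(u)-\min B\le1$. If, in addition, $u^+$ is within distance $1/100$ of $u-\nabla^2B(u)^{-1}\nabla B(u)$ in the norm of $\nabla^2B(u)$, then $u^+$ is in the domain of $B$ and $\delta_B(u^+)\le1/20$.
\end{fact}

\begin{fact}[\cite{kl}]\label{F:cov}
There is an absolute constant $C$ with the following property. Let $z_1,\dots,z_k$ be independent samples of $\cN(0,\Sigma)$, where $\Sigma\preceq I$. If $0<\eta<1$, $t\ge1$ and $k\ge C(\tr\Sigma+t)/\eta^2$, then with probability at least $1-e^{-t}$ the matrix $\frac1k\sum_iz_iz_i^T-\Sigma$ has operator norm at most $\eta$.
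\end{fact}

\begin{fact}\label{F:mm}
Products, inverses and Cholesky factors of $n\times n$ matrices cost $O(n^{2.372})$ operations~\cite{alman,bcs}. The product of an $n\times n$ matrix and an $n\times n^{0.17}$ matrix costs $n^2\log^{O(1)}n$ operations, by~\cite{coppersmith} and the symmetry of matrix multiplication in its three dimensions~\cite{bcs}.
\end{fact}

Matrices whose dimensions are larger by a factor $\tO(1)$ are handled in blocks.

\begin{lemma}\label{L:overlap}
Let $A$ be a $d\times d$ diagonal matrix with entries $\alpha_i\in[1-\tau,1]$, and suppose that $\|\mu\|\le\ell^{-2}$ and $\tau\sqrt d\le\ell^{-2}$. A set of probability $\beta$ under $\cN(0,I)$ has probability at most $e\beta+e^{3-\ell^2/2}$ under $\cN(\mu,A^2)$.
\end{lemma}
\begin{proof}
At the point $\mu+Az$, the logarithm of the ratio of the second density to the first is
\[
\tfrac12\|\mu\|^2+\sum_i\big(\tfrac12(\alpha_i^2-1)-\log\alpha_i\big)+\Gamma,
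\qquad\Gamma=\ip{A\mu}{z}-\tfrac12\sum_i(1-\alpha_i^2)(z_i^2-1).
\]
The terms other than $\Gamma$ sum to $O(\ell^{-4})\le1/2$. Let $z\sim\cN(0,I)$. For $s\ge0$ we have $\mathbb{E}\,e^{-s(z_i^2-1)}\le e^{s^2}$, so the Cauchy--Schwarz inequality gives $\mathbb{E}\,e^{\ell^2\Gamma}\le e^3$. Hence $\Gamma\le1/2$, and the ratio is at most $e$, except with probability $e^{3-\ell^2/2}$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{alman} J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, and R.~Zhou. More asymmetry yields faster matrix multiplication. In \emph{SODA}, 2025.

\bibitem{angluin} D.~Angluin. Queries and concept learning. \emph{Machine Learning}, 2:319--342, 1988.

\bibitem{av} D.~S. Atkinson and P.~M. Vaidya. A cutting plane algorithm for convex programming that uses analytic centers. \emph{Math. Program.}, 69:1--43, 1995.

\bibitem{bjlls} S.~Bubeck, Q.~Jiang, Y.~T. Lee, Y.~Li, and A.~Sidford. Complexity of highly parallel non-smooth convex optimization. In \emph{NeurIPS}, 2019.

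\bibitem{bcs} P.~B\"urgisser, M.~Clausen, and M.~A. Shokrollahi. \emph{Algebraic Complexity Theory}. Springer, 1997.

\bibitem{resque} Y.~Carmon, A.~Jambulapati, Y.~Jin, Y.~T. Lee, D.~Liu, A.~Sidford, and K.~Tian. ReSQueing parallel and private stochastic convex optimization. In \emph{FOCS}, 2023.

\bibitem{cheney} E.~W. Cheney and A.~A. Goldstein. Newton's method for convex programming and Tchebycheff approximation. \emph{Numer. Math.}, 1:253--268, 1959.

\bibitem{cls} M.~B. Cohen, Y.~T. Lee, and Z.~Song. Solving linear programs in the current matrix multiplication time. \emph{J. ACM}, 68(1), 2021.

\bibitem{coppersmith} D.~Coppersmith. Rapid multiplication of rectangular matrices. \emph{SIAM J. Comput.}, 11:467--471, 1982.

\bibitem{cutkosky} A.~Cutkosky. Anytime online-to-batch, optimism and acceleration. In \emph{ICML}, 2019.

\bibitem{drori} Y.~Drori and M.~Teboulle. An optimal variant of Kelley's cutting-plane method. \emph{Math. Program.}, 160:321--351, 2016.

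\bibitem{dbw} J.~C. Duchi, P.~L. Bartlett, and M.~J. Wainwright. Randomized smoothing for stochastic optimization. \emph{SIAM J. Optim.}, 22:674--701, 2012.

\bibitem{ene} A.~Ene and H.~L. Nguyen. A faster strongly polynomial time algorithm for submodular function minimization. arXiv:2610.25403, 2026.

\bibitem{jlsw} H.~Jiang, Y.~T. Lee, Z.~Song, and S.~C. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. In \emph{STOC}, 2020.

\bibitem{karmarkar} N.~Karmarkar. A new polynomial-time algorithm for linear programming. \emph{Combinatorica}, 4:373--395, 1984.

\bibitem{kelley} J.~E. Kelley, Jr. The cutting-plane method for solving convex programs. \emph{J. SIAM}, 8:703--712, 1960.

\bibitem{kl} V.~Koltchinskii and K.~Lounici. Concentration inequalities and moment bounds for sample covariance operators. \emph{Bernoulli}, 23:110--133, 2017.

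\bibitem{lan} G.~Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. \emph{Math. Program.}, 149:1--45, 2015.

\bibitem{lsw} Y.~T. Lee, A.~Sidford, and S.~C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. In \emph{FOCS}, 2015.

\bibitem{lovasz} L.~Lov\'asz. Submodular functions and convexity. In \emph{Mathematical Programming: The State of the Art}, pages 235--257. Springer, 1983.

\bibitem{ny} A.~S. Nemirovski and D.~B. Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.

\bibitem{nesterov} Y.~Nesterov. \emph{Introductory Lectures on Convex Optimization}. Kluwer, 2004.

\bibitem{ns} Y.~Nesterov and V.~Shikhman. Quasi-monotone subgradient methods for nonsmooth convex minimization. \emph{J. Optim. Theory Appl.}, 165:917--940, 2015.

\bibitem{sarlos} T.~Sarl\'os. Improved approximation algorithms for large matrices via random projections. In \emph{FOCS}, 2006.

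\bibitem{vaidya} P.~M. Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{Math. Program.}, 73:291--341, 1996.

\end{thebibliography}

\end{document}
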